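\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator{\supp}{supp}

\title[Sharp Carleson constants]{Sharp constants in Carleson's theorems: the exact interpolation bound and the embedding constant $e$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $0<\delta<1$, and consider the sequences $(z_j)$ in the unit disk for which
\[
 \prod_{k\ne j}\left|\frac{z_j-z_k}{1-\overline{z_k}z_j}\right|\ge\delta
 \qquad\text{for every }j.
\]
We prove that the supremum of their $H^\infty$ interpolation constants is exactly
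\[
 \exp(t+\sinh t),\qquad \cosh t=1+\log(1/\delta),\quad t>0.
\]
We also find the best constant in the reproducing kernel form of the Carleson embedding theorem. For $f\in H^p$, $0<p<\infty$,
\[
 \int_\D|f|^p\dd\mu\le e\,\norm f_p^p\,
 \sup_{z\in\supp\mu}\int_\D\frac{1-|z|^2}{|1-\overline zw|^2}\dd\mu(w),
\]
and $e$ cannot be lowered. The earlier constant was $2e$. Both upper bounds come from a nonlinear Schur test for Cauchy matrices. Their sharpness is shown by the zero sets of the covering maps of $\D\setminus\{w:w^m=\delta^m\}$, with $m\to\infty$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $H^p$ be the Hardy space of the unit disk $\D$, with norm $\norm{\cdot}_p$ taken with respect to normalized arc length on $\T$. For $z,w\in\D$ put
\[
 \rho(z,w)=\left|\frac{z-w}{1-\overline wz}\right|,
 \qquad
 \sigma(z,w)=1-\rho(z,w)^2=\frac{(1-|z|^2)(1-|w|^2)}{|1-\overline wz|^2}.
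\]
Given a finite or infinite sequence $Z=(z_j)$ of distinct points of $\D$, write
\[
 \sigma_{jk}=\sigma(z_j,z_k),\qquad
 \delta_j=\prod_{k\ne j}\rho(z_j,z_k),\qquad
 \delta(Z)=\inf_j\delta_j.
\]
The interpolation constant $M(Z)$ is the least $M$ such that any values $a_j$ with $|a_j|\le1$ are taken at the points $z_j$ by some $f\in H^\infty$ with $\norm f_\infty\le M$.

In 1958, Carleson proved that $M(Z)<\infty$ if and only if $\delta(Z)>0$ \cite{Carleson1958}. The sharp form of his theorem is the value of
\[
 \Mcal(\delta)=\sup\{M(Z):\delta(Z)\ge\delta\},\qquad 0<\delta<1.
\]
Earl's construction \cite{Earl1970} and the formula of Jones \cite{Jones1983}, as refined by Vinogradov, Gorin, and Khrushchev \cite{VGK1981}, give respectively
\begin{equation}
\label{eq:old}
 \Mcal(\delta)\le\left(\frac{1+\sqrt{1-\delta^2}}{\delta}\right)^2,
 \qquad
 \Mcal(\delta)\le\frac{2e}{\delta}\left(1+2\log\frac1\delta\right).
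\end{equation}
The second bound has the right order as $\delta\to0$ \cite[Chapter VII, \S1]{Garnett}. To our knowledge, $\Mcal(\delta)$ has not been computed for any $\delta$, and its leading coefficient at $0$ has not been found. Nicolau, Ortega-Cerd\`a, and Seip \cite{NOS2004} compared $M(Z)$ with Havin's characteristic
\[
 c_H(Z)=\sup_j\sum_k\frac{\sigma_{jk}}{\delta_k}.
\]
They placed the best $K$ in $M(Z)\le Kc_H(Z)$ in the interval $[\pi/\log4,\,2e]$, leaving its value open. They also proved a sharp bound with constant $e$ for a different characteristic, which involves an auxiliary analytic function.

The same question arises for Carleson's embedding theorem \cite{Carleson1962}. For a finite positive Borel measure $\mu$ on $\D$, set
\[
 A(\mu)=\sup_{\norm f_2\le1}\int_\D|f|^2\dd\mu,
 \qquad
 \varphi_\mu(z)=\int_\D\frac{1-|z|^2}{|1-\overline zw|^2}\dd\mu(w),
\]
and
\[
 C(\mu)=\sup_{\supp\mu}\varphi_\mu,\qquad C^*(\mu)=\sup_\D\varphi_\mu.
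\]
Testing on normalized reproducing kernels gives $C(\mu)\le C^*(\mu)\le A(\mu)$. In the other direction, the best bound we know of is $A(\mu)\le2eC(\mu)$, due to Petermichl, Treil, and Wick \cite{PTW2007}. The model case is Lebesgue measure on $[0,1)$, for which $\int|f|^2\dd\mu$ is the quadratic form of the Hilbert matrix. There $A(\mu)=\pi$ and $\varphi_\mu(r)=1+r$, so this measure, which reaches $\T$ at one point only, gives the quotient $A(\mu)/C(\mu)=\pi/2$.

We solve these problems by an argument that resembles the one Wulan, Zhou, and Zhu used for the Hilbert matrix on weighted Bergman spaces \cite{WZZ2026}. They take a power of the function to reach a Hilbert space and then pass to finite sections. The resulting positive nonlinear problem is controlled by one supersolution, valid for all sections, and a tangent inequality makes the test linear. They also show that a profile with several boundary singularities can beat the one-point profile in a high-power limit. Similar steps appear below, although none of their theorems is needed. The difficulty here is that our matrices have oscillating entries. Positivity is recovered from Cauchy's determinant, which turns the characteristic polynomial into the partition function of a repulsive lattice gas.

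\subsection{Main results}
The first theorem is the sharp interpolation bound.

\begin{theorem}
\label{thm:interpolation}
Let $0<\delta<1$, and define $t>0$ by $\cosh t=1+\log(1/\delta)$. Then
\[
 \Mcal(\delta)=\min_{h>0}\left(1+\frac1h\right)\delta^{-1-2h}=\exp(t+\sinh t).
\]
In particular,
\begin{align*}
 \Mcal(\delta)&=\frac e\delta\left(1+2\log\frac1\delta+o(1)\right)&&(\delta\to0),\\
 \Mcal(\delta)&=1+2\sqrt{2(1-\delta)}+O(1-\delta)&&(\delta\to1).
\end{align*}
\end{theorem}

Thus the second bound in \eqref{eq:old} is asymptotically twice the true value as $\delta\to0$, while the first is correct to first order as $\delta\to1$. At $\delta=1/2$ the true value is $11.99\ldots$, and the two bounds are $13.92\ldots$ and $25.94\ldots$.

For embeddings we prove a weighted inequality that needs no Carleson condition.

\begin{theorem}
\label{thm:embedding}
Let $\mu$ be a finite positive Borel measure on $\D$, and let $0<p<\infty$. Then
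\begin{equation}
\label{eq:weighted}
 \int_\D|f|^pe^{-\varphi_\mu}\dd\mu\le\norm f_p^p,\qquad f\in H^p.
\end{equation}
Consequently,
\[
 A(\mu)\le e\,C(\mu).
\]
The constant $e$ is best possible, even if $C(\mu)$ is replaced by $C^*(\mu)$.
\end{theorem}

The weight $e^{-\varphi_\mu}$ is familiar from Uchiyama's lemma, on which \cite{PTW2007} is based. That lemma controls a measure built from $\Delta\varphi_\mu$, and the passage back to $\mu$ costs a factor $2$. Inequality \eqref{eq:weighted} concerns $\mu$ itself.

The next result answers the question left in \cite{NOS2004}. It also gives the sharp Riesz bounds for the normalized kernels
\[
 \kappa_j(z)=\frac{\sqrt{1-|z_j|^2}}{1-\overline{z_j}z},
\]
and so the sharp form of the $H^2$ theorem of Shapiro and Shields \cite{ShapiroShields1961}.

\begin{theorem}
\label{thm:riesz}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $\delta(Z)>0$, then $M(Z)\le e\,c_H(Z)$. The constant $e$ is best possible.
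\item If $0<\delta<1$ and $\delta(Z)\ge\delta$, then every finitely supported $(c_j)$ satisfies
\[
 \frac{\delta}{\Mcal(\delta)}\sum_j|c_j|^2
 \le\Big\|\sum_jc_j\kappa_j\Big\|_2^2
 \le\delta\,\Mcal(\delta)\sum_j|c_j|^2.
\]
Both constants are best possible for every $\delta$.
\end{enumerate}
\end{theorem}

All the upper bounds follow from one criterion. For weights $w_j\ge0$ let
\[
 G_{jk}=\langle\kappa_k,\kappa_j\rangle
 =\frac{\sqrt{(1-|z_j|^2)(1-|z_k|^2)}}{1-z_j\overline{z_k}},
 \qquad
 G(w)=\big(\sqrt{w_jw_k}\,G_{jk}\big)_{j,k}.
\]
Matrix norms are operator norms on $\ell^2$. For an infinite matrix this means the supremum over finite sections.

\begin{theorem}
\label{thm:schur}
Let $K>0$. Suppose that there are numbers $h_j>0$ with
\begin{equation}
\label{eq:super}
 w_j\prod_k(1+\sigma_{jk}h_k)\le Kh_j\qquad\text{for every }j,
\end{equation}
where the product includes $k=j$, with $\sigma_{jj}=1$. Then $\norm{G(w)}\le K$.
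\end{theorem}

Note that $\sigma_{jk}=|G_{jk}|^2$. The test therefore involves the squares of the entries, whereas Schur's test involves their first powers.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} expresses the constants as matrix norms and derives a positive recursion for the finite sections. The upper bounds are proved in Section \ref{sec:proofs}. Section \ref{sec:sharp} constructs one family of sequences that shows all of them to be sharp. Section \ref{sec:scope} gives an application to Hilbert's inequality and describes the limits of the method. Two elementary calculations are left to Appendix \ref{app:identities}.

\section{Preliminaries and the determinant reduction}
\label{sec:prelim}

\subsection{The power reduction}

The exponent $p$ can be removed at the outset.

\begin{lemma}
\label{lem:power}
For every finite positive measure $\mu$ on $\D$ and every $0<p<\infty$,
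\[
 \sup_{\norm f_p\le1}\int_\D|f|^p\dd\mu=A(\mu).
\]
\end{lemma}

\begin{proof}
Write a nonzero $f\in H^p$ as $BF$, where $B$ is a Blaschke product, $F$ has no zeros, and $\norm F_p=\norm f_p$. The function $g=F^{p/2}$ satisfies $|f|^p\le|g|^2$ in $\D$ and $\norm g_2^2=\norm f_p^p$. This gives one inequality. The other follows on exchanging $p$ and $2$.
\end{proof}

\subsection{Finite matrices}

Let $[z]$ denote the unit mass at $z$, and put
\[
 \mu_w=\sum_jw_j(1-|z_j|^2)[z_j].
\]
If $Tf=(\sqrt{w_j}\langle f,\kappa_j\rangle)_j$, then $\norm{Tf}^2=\int|f|^2\dd\mu_w$ and $TT^*=G(w)$. Hence
\begin{equation}
\label{eq:dictionary}
 \norm{G(w)}=A(\mu_w),
 \qquad
 \varphi_{\mu_w}(z)=\sum_k\sigma(z,z_k)w_k.
\end{equation}
In particular, $\norm{G(w)}$ is nondecreasing in each $w_j$, and it is homogeneous of degree one in $w$.

The following identities are classical; see \cite{ShapiroShields1961} and \cite[Chapter VII]{Garnett}. We include the proofs because exact equality is needed.

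\begin{lemma}
\label{lem:duality}
Suppose that $\delta(Z)>0$. Then
\[
 M(Z)=\norm{G\big((\delta_j^{-1})_j\big)},
 \qquad
 \inf_{c\ne0}\frac{\norm{\sum_jc_j\kappa_j}_2^2}{\sum_j|c_j|^2}
 =\norm{G\big((\delta_j^{-2})_j\big)}^{-1},
\]
where the infimum is over finitely supported $c$.
\end{lemma}

\begin{proof}
First let $Z$ consist of $n$ points, and put
\[
 b_j(z)=\frac{z-z_j}{1-\overline{z_j}z},\qquad B=\prod_jb_j,\qquad B_j=B/b_j.
\]
Then $|B_j(z_j)|=(1-|z_j|^2)|B'(z_j)|=\delta_j$. Let $f_0$ be a polynomial with $f_0(z_j)=a_j$. The least norm of a bounded interpolant is the distance from $f_0/B$ to $H^\infty$ in $L^\infty(\T)$. By duality and the residue theorem, this distance is
\[
 \sup_{F\in H^1,\ \norm F_1\le1}\left|\frac1{2\pi i}\int_\T\frac{f_0F}{B}\dd z\right|
 =\sup_{F\in H^1,\ \norm F_1\le1}\left|\sum_j\frac{a_jF(z_j)}{B'(z_j)}\right|.
\]
Maximizing over $|a_j|\le1$ gives
\[
 M(Z)=\sup_{F\in H^1,\ \norm F_1\le1}\sum_j\frac{1-|z_j|^2}{\delta_j}|F(z_j)|.
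\]
The first identity now follows from Lemma \ref{lem:power} and \eqref{eq:dictionary}.

The span of the $\kappa_j$ consists of the functions $q(z)/\prod_k(1-\overline{z_k}z)$ with $\deg q<n$. It contains $g_j=B_j\kappa_j/B_j(z_j)$, and $\langle g_j,\kappa_k\rangle$ is $1$ for $j=k$ and $0$ otherwise. So $(g_j)$ is the dual basis, and its Gram matrix is $G^{-1}$. On $\T$ we have $B_j\kappa_j=B\overline z\,\overline{\kappa_j}$, and therefore
\[
 \Big\|\sum_jc_jg_j\Big\|_2=\Big\|\sum_j\overline{c_j/B_j(z_j)}\,\kappa_j\Big\|_2.
\]
Thus $\norm{G^{-1}}=\norm{G((\delta_j^{-2})_j)}$, which is the second identity.

Now let $Z$ be infinite, and let $Z_n$ consist of its first $n$ points. A normal family argument gives $M(Z_n)\uparrow M(Z)$. The infimum in the lemma is likewise the limit of the infima for $Z_n$. The products $\delta_j(Z_n)$ decrease to $\delta_j$, so for $s=1,2$ and $l\le n$,
\[
 \norm{G_{Z_l}\big((\delta_j(Z_n)^{-s})_j\big)}
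 \le\norm{G_{Z_n}\big((\delta_j(Z_n)^{-s})_j\big)}
 \le\norm{G_Z\big((\delta_j^{-s})_j\big)}.
\]
Letting first $n$ and then $l$ tend to infinity proves both identities.
\end{proof}

\subsection{The positive recursion}

In this subsection $Z$ has $n$ points. For $x\in[0,\infty)^n$, let $[0,x]$ be the box of vectors $y$ with $0\le y_j\le x_j$, and put
\[
 P(x)=\det\big(I-G(x)\big).
\]
We have
\begin{equation}
\label{eq:box}
 \norm{G(x)}<1\quad\Longleftrightarrow\quad P>0\text{ on }[0,x].
\end{equation}
The forward implication follows from the monotonicity of the norm. For the converse, $P(sx)=\prod_i(1-s\lambda_i)$, where $\lambda_i\ge0$ are the eigenvalues of $G(x)$. If this is positive for $0\le s\le1$, then every $\lambda_i$ is less than $1$.

By Cauchy's identity \eqref{eq:cauchy}, the expansion of $P$ in principal minors is
\begin{equation}
\label{eq:gas}
 P(x)=\sum_{S\subset\{1,\dots,n\}}(-1)^{|S|}\prod_{j\in S}x_j
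 \prod_{\substack{j,k\in S\\ j<k}}(1-\sigma_{jk}).
\end{equation}
The arguments of the entries $G_{jk}$ have disappeared, and $P$ is affine in each variable.

Let $x^{(j)}$ be the vector $x$ with its $j$th coordinate replaced by $0$. For $1\le k\le n+1$, define $x^{(j,k)}$ by
\[
 x^{(j,k)}_l=
 \begin{cases}
 0,&l=j,\\
 (1-\sigma_{jl})x_l,&l<k,\ l\ne j,\\
 x_l,&l\ge k,\ l\ne j.
 \end{cases}
\]
Whenever $P(x)>0$, put
\[
 u_j(x)=\frac{P(x^{(j)})}{P(x)}-1.
\]

\begin{lemma}
\label{lem:recursion}
If $P>0$ on $[0,x^{(j)}]$, then
\begin{equation}
\label{eq:ratio}
 \frac{P(x)}{P(x^{(j)})}
 =1-x_j\prod_{k\ne j}\Big(1+\sigma_{jk}u_k\big(x^{(j,k)}\big)\Big),
\end{equation}
and each factor in the product is positive. If $P>0$ on $[0,x]$, then $u_j(x)\ge0$ and
\begin{equation}
\label{eq:recursion}
 \frac{u_j(x)}{1+u_j(x)}
 =x_j\prod_{k\ne j}\Big(1+\sigma_{jk}u_k\big(x^{(j,k)}\big)\Big).
\end{equation}
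\end{lemma}

\begin{proof}
Split \eqref{eq:gas} according to whether $j\in S$. This gives
\[
 P(x)=P(x^{(j)})-x_jP(x^{(j,n+1)}).
\]
All the vectors $x^{(j,k)}$ lie in $[0,x^{(j)}]$. Moreover, $x^{(j,1)}=x^{(j)}$ and $x^{(j,j+1)}=x^{(j,j)}$. For $k\ne j$, the vector $x^{(j,k+1)}$ arises from $y=x^{(j,k)}$ by multiplying the $k$th coordinate by $1-\sigma_{jk}$. Since $P$ is affine in that coordinate,
\[
 P(x^{(j,k+1)})=(1-\sigma_{jk})P(y)+\sigma_{jk}P(y^{(k)})
 =P(y)\big(1+\sigma_{jk}u_k(y)\big).
\]
The last factor is thus a quotient of positive numbers, and multiplying over $k$ proves \eqref{eq:ratio}. If also $P(x)>0$, then the left side of \eqref{eq:ratio} equals $1/(1+u_j(x))$ and lies in $(0,1]$. The remaining assertions follow.
\end{proof}

\subsection{Supersolutions and their use in this paper}

Schur's test cannot be applied to $G$ directly. For the points $j+i$, $j\in\mathbb Z$, of the upper half-plane, the Gram matrix is bounded, but the moduli of its entries behave like $2/|j-k|$ and form an unbounded matrix. Equation \eqref{eq:recursion} supplies the missing positivity. It plays the part of the nonlinear Perron equation in \cite{WZZ2026}, and \eqref{eq:super} says that $h$ is a supersolution of it for $x=w/K$.

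The tools we apply to \eqref{eq:gas} come from statistical mechanics, where such a sum is the partition function of a repulsive lattice gas at negative fugacity. Scott and Sokal \cite{ScottSokal2005} give a full account, including the recursion of Lemma \ref{lem:recursion}.
\begin{enumerate}[label=(\roman*)]
\item The induction in Section \ref{sec:schur} is Dobrushin's \cite{Dobrushin1996}, in the version for soft interactions due to Sokal \cite{Sokal2001}.
\item Its exponential form, used in Section \ref{sec:embedding}, is the Koteck\'y--Preiss condition \cite{KoteckyPreiss1986}.
\item The converse in Lemma \ref{lem:converse} is modeled on Shearer's proof that the Lov\'asz local lemma is sharp on trees \cite{Shearer1985}.
\end{enumerate}
What is added here is the link with Carleson's theorems, together with a family of sequences in $\D$ for which the criterion loses nothing.

\section{Proofs of the upper bounds}
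\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:schur}}
\label{sec:schur}

Deleting points preserves \eqref{eq:super}, so we may assume that $Z$ is finite. With $x=w/K$, the hypothesis reads
\[
 x_j\prod_{k\ne j}(1+\sigma_{jk}h_k)\le\frac{h_j}{1+h_j}.
\]
We claim that every $y\in[0,x]$ satisfies
\begin{equation}
\label{eq:claim}
 P(y)>0\qquad\text{and}\qquad u_j(y)\le h_j\quad\text{for all }j.
\end{equation}
The proof is by induction on the number of nonzero coordinates of $y$. For $y=0$ we have $P(y)=1$ and $u_j(y)=0$.

Let $y\ne0$, and take any $j$ with $y_j>0$. Each vector in $[0,y^{(j)}]$ has fewer nonzero coordinates than $y$, and hence satisfies \eqref{eq:claim}. Formula \eqref{eq:ratio} therefore applies and gives
\[
 \frac{P(y)}{P(y^{(j)})}
 \ge1-x_j\prod_{k\ne j}(1+\sigma_{jk}h_k)
 \ge\frac1{1+h_j}.
\]
Thus $P(y)>0$ and $u_j(y)\le h_j$. For the indices with $y_j=0$ we have $u_j(y)=0$. This proves \eqref{eq:claim}, and \eqref{eq:box} gives $\norm{G(w)}<K$ on every finite section. \qed

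\subsection{The upper bound in Theorem \ref{thm:embedding}}
\label{sec:embedding}

By Lemma \ref{lem:power}, applied to $e^{-\varphi_\mu}\mu$, it is enough to treat $p=2$.

Suppose first that $\mu$ has finite support. Then $\mu=\mu_h$ for a finite sequence $Z$ and weights $h_j>0$. Put $w_j=h_je^{-\varphi_\mu(z_j)}$. The tangent inequality $\log(1+s)\le s$ and \eqref{eq:dictionary} give
\[
 w_j\prod_k(1+\sigma_{jk}h_k)
 \le w_j\exp\Big(\sum_k\sigma_{jk}h_k\Big)=h_j.
\]
Theorem \ref{thm:schur} yields $A(\mu_w)\le1$. Since $\mu_w=e^{-\varphi_\mu}\mu$, this is \eqref{eq:weighted}.

Next let $\mu$ be carried by $E=\{|z|\le r\}$ with $r<1$. Choose finitely supported positive measures $\mu_n$ on $E$ that converge weak-$*$ to $\mu$. The kernel defining $\varphi_\mu$ is continuous on $E\times E$, so $\varphi_{\mu_n}\to\varphi_\mu$ uniformly on $E$. Hence \eqref{eq:weighted} passes to the limit.

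For a general $\mu$, let $\nu$ be its restriction to $\{|z|\le r\}$. Then $\varphi_\nu\le\varphi_\mu$, and
\[
 \int_{|z|\le r}|f|^2e^{-\varphi_\mu}\dd\mu
 \le\int_\D|f|^2e^{-\varphi_\nu}\dd\nu\le\norm f_2^2.
\]
Letting $r\uparrow1$ proves \eqref{eq:weighted}.

Finally, suppose that $0<C(\mu)<\infty$; the other cases are trivial. The potential of $\mu/C(\mu)$ is at most $1$ on its support. Applying \eqref{eq:weighted} to this measure gives $A(\mu)\le eC(\mu)$. \qed

\subsection{The upper bounds in Theorems \ref{thm:interpolation} and \ref{thm:riesz}}

For $L>0$ define
\[
 \Lambda(L)=\min_{h>0}\left(1+\frac1h\right)e^{Lh}.
\]
Take $w_j=1$ and $h_j=h$ in Theorem \ref{thm:schur}, and use the tangent inequality for the factors with $k\ne j$. After minimizing in $h$, we obtain
\begin{equation}
\label{eq:gram}
 \sup_j\sum_{k\ne j}\sigma_{jk}\le L
 \quad\Longrightarrow\quad
 \norm G\le\Lambda(L).
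\end{equation}

Now assume that $\delta(Z)\ge\delta$, and let $L=2\log(1/\delta)$. Then
\[
 \sum_{k\ne j}\sigma_{jk}\le-\sum_{k\ne j}\log(1-\sigma_{jk})=2\log\frac1{\delta_j}\le L.
\]
By \eqref{eq:gram}, Lemma \ref{lem:duality}, and monotonicity in the weights,
\begin{equation}
\label{eq:upper}
 M(Z)\le\frac{\Lambda(L)}\delta,
 \qquad
 \frac{\delta^2}{\Lambda(L)}\sum_j|c_j|^2
 \le\Big\|\sum_jc_j\kappa_j\Big\|_2^2
 \le\Lambda(L)\sum_j|c_j|^2.
\end{equation}
We show in Section \ref{sec:sharp} that $\Mcal(\delta)=\Lambda(L)/\delta$. With that identity, \eqref{eq:upper} gives the inequalities in Theorem \ref{thm:riesz}(ii).

For Theorem \ref{thm:riesz}(i), take $w_j=1/\delta_j$. By Lemma \ref{lem:duality} and \eqref{eq:dictionary}, we have $M(Z)=A(\mu_w)$ and $c_H(Z)=C(\mu_w)$. Section \ref{sec:embedding} then gives $M(Z)\le e\,c_H(Z)$. \qed

\section{An explicit asymptotically extremal family}
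\label{sec:sharp}

Throughout this section, $0<\delta<1$ and $L=2\log(1/\delta)$. To lose nothing in Section \ref{sec:proofs}, we need sequences in which every $\sigma_{jk}$ with $j\ne k$ is small and every row sum is close to $L$. Orbits of Fuchsian groups have identical rows, which makes them natural candidates.

\subsection{Covering maps and the high-power limit}

For $m\ge1$, let
\[
 \Omega_m=\{w\in\D:w^m\ne\delta^m\}.
\]
Let $\pi_m\colon\D\to\Omega_m$ be the universal covering map with $\pi_m(0)=0$ and $\pi_m'(0)>0$, and put
\[
 Z_m=\pi_m^{-1}(0),\qquad d_m=\pi_m'(0).
\]

\begin{lemma}
\label{lem:cover}
The sequences $Z_m$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item Every product $\delta_j$ of $Z_m$ equals $d_m$. Moreover, $d_m\ge\delta$ and $d_m\to\delta$.
\item The numbers $\varepsilon_m=\sup_{j\ne k}\sigma_{jk}$ tend to $0$.
\item The sum $\sum_{k\ne j}\sigma_{jk}$ does not depend on $j$, and it tends to $L$.
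\item For every $z\in\D$ we have $\sum_k\sigma(z,z_k)\le1+L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Gamma$ of covering transformations preserves $\rho$ and acts transitively on $Z_m$. Hence $\delta_j$, $\sup_{k\ne j}\sigma_{jk}$, and $\sum_{k\ne j}\sigma_{jk}$ are independent of $j$, and we may compute them at the point $0$.

We first verify the classical formula
\begin{equation}
\label{eq:myrberg}
 |\pi_m(z)|=\prod_k\rho(z,z_k).
\end{equation}
The function $\pi_m$ is bounded by $1$ and has simple zeros at $Z_m$. If $B$ is the Blaschke product with these zeros, then $|\pi_m|\le|B|\le1$, and $|B|$ is $\Gamma$-invariant. Thus $\log|B/\pi_m|=V\circ\pi_m$, where $V$ is harmonic in $\Omega_m$ and
\[
 0\le V(w)\le\log\frac1{|w|}.
\]
Being bounded near the punctures, $V$ extends harmonically to $\D$. It tends to $0$ on $\T$, so it vanishes identically. This proves \eqref{eq:myrberg}. Dividing by $|z|$ and letting $z\to0$ shows that $\delta_j=d_m$.

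The disk $\delta\D$ is a simply connected subset of $\Omega_m$, so $\pi_m$ has an inverse branch $\delta\D\to\D$ fixing $0$. The Schwarz lemma gives $d_m\ge\delta$.

Let $\pi_*$ be a locally uniform limit of a subsequence of $(\pi_m)$. Since $\pi_*'(0)\ge\delta$, it is not constant. Suppose that it takes a value $w_0$ with $|w_0|=\delta$. By Rouch\'e's theorem, $\pi_m(\D)$ then contains a fixed neighborhood of $w_0$ for all large $m$ in the subsequence. This is impossible, because that neighborhood contains a puncture of $\Omega_m$ when $m$ is large. Hence $\pi_*(\D)\subset\delta\D$ by connectedness, and the Schwarz lemma forces $\pi_*(z)=\delta z$.

It follows that $\pi_m(z)\to\delta z$ locally uniformly, which completes (i). By Hurwitz's theorem, the nonzero points of $Z_m$ eventually lie outside any given compact subset of $\D$. Since $\sigma(0,z)=1-|z|^2$, this proves (ii).

For $0\le s\le\varepsilon_m$ we have $s\le-\log(1-s)\le s/(1-\varepsilon_m)$. Therefore
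\[
 2(1-\varepsilon_m)\log\frac1{d_m}\le\sum_{k\ne j}\sigma_{jk}\le2\log\frac1{d_m},
\]
and (iii) follows from (i) and (ii).

It remains to prove (iv). If $|\pi_m(z)|\ge\delta$, then \eqref{eq:myrberg} gives
\[
 \sum_k\sigma(z,z_k)\le-\log|\pi_m(z)|^2\le L.
\]
If $0<|\pi_m(z)|<\delta$, take the inverse branch $\psi\colon\delta\D\to\D$ with $\psi(\pi_m(z))=z$, and let $z_j=\psi(0)$. The Schwarz--Pick lemma gives $\rho(z,z_j)\le|\pi_m(z)|/\delta$. By \eqref{eq:myrberg}, $\prod_{k\ne j}\rho(z,z_k)\ge\delta$, and so $\sum_{k\ne j}\sigma(z,z_k)\le L$. For $z=z_j$ the same bound follows from (i). The remaining term is at most $1$.
\end{proof}

\subsection{A converse to the supersolution test}

When all interactions are weak, the recursion \eqref{eq:recursion} can also be estimated from below.

\begin{lemma}
\label{lem:converse}
Let $L>0$ and $0<K<\Lambda(L)$. There is an $\varepsilon>0$ with the following property. If a nonempty sequence $Z$ satisfies
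\[
 \sigma_{jk}\le\varepsilon\quad\text{for all }j\ne k,
 \qquad
 \sum_{k\ne j}\sigma_{jk}>L-\varepsilon\quad\text{for all }j,
\]
then $\norm G\ge K$.
\end{lemma}

\begin{proof}
Put $\xi=1/K$, and fix $\eta$ with $1/\Lambda(L)<\eta<\xi$. Starting from $a_0=0$, define
\[
 \frac{a_{i+1}}{1+a_{i+1}}=\eta e^{La_i}
\]
for as long as the right side is less than $1$. This process stops. Otherwise the $a_i$ would be increasing and bounded by $L^{-1}\log(1/\eta)$. Their limit $a>0$ would satisfy $1/\eta=(1+1/a)e^{La}\ge\Lambda(L)$, contrary to the choice of $\eta$. Denote the terms obtained by $a_0,\dots,a_{N-1}$, so that
\[
 \eta e^{La_{N-1}}\ge1.
\]
Since $\xi>\eta$, we can choose $0<\varepsilon<\min\{1,L/N\}$ so small that
\begin{equation}
\label{eq:epsilon}
 (1-\varepsilon)^N\xi\,(1+\varepsilon a_i)^{(L-N\varepsilon)/\varepsilon}
 \ge\eta e^{La_i},\qquad 0\le i<N.
\end{equation}

Let $Z$ be as in the statement, and suppose that $\norm G<K$. For each $j$, choose a finite index set $F_j$, not containing $j$, with
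\[
 \sum_{k\in F_j}\sigma_{jk}>L-\varepsilon.
\]
Fix an index $j_0$, and define finite sets by
\[
 S_0=\{j_0\},\qquad S_{n+1}=S_n\cup\bigcup_{j\in S_n}F_j.
\]
We work on the finite section $S=S_N$. Every $y\in[0,\xi]^S$ has $\norm{G(y)}\le\xi\norm G<1$. By \eqref{eq:box} and Lemma \ref{lem:recursion}, all the $u_j$ are nonnegative on this cube, and \eqref{eq:recursion} holds there.

For $0\le n\le N$, call $(j,y)$ a \emph{pair of level $n$} if
\begin{itemize}
\item $j\in S_n$, $y\in[0,\xi]^S$, and $y_j\ne0$;
\item at most $n$ coordinates of $y$ vanish;
\item every nonzero coordinate of $y$ is at least $(1-\varepsilon)^n\xi$.
\end{itemize}
Suppose that, for some $0\le i<N$, we know that
\begin{equation}
\label{eq:level}
 u_j(y)\ge a_i\qquad\text{for all pairs of level }N-i.
\end{equation}
This is true for $i=0$. Let $(j,y)$ be a pair of level $n=N-i-1$, and put $F=\{k\in F_j:y_k\ne0\}$. At most $n$ indices of $F_j$ are missing from $F$, so
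\[
 \sum_{k\in F}\sigma_{jk}\ge L-(n+1)\varepsilon\ge L-N\varepsilon.
\]
Let $k\in F$. In passing from $y$ to $y^{(j,k)}$, the $j$th coordinate becomes zero, the $k$th is unchanged, and the others are multiplied by numbers in $[1-\varepsilon,1]$. Hence $(k,y^{(j,k)})$ is a pair of level $n+1=N-i$.

Bernoulli's inequality gives $1+sa\ge(1+\varepsilon a)^{s/\varepsilon}$ for $0\le s\le\varepsilon$ and $a\ge0$. The factors in \eqref{eq:recursion} with $k\notin F$ are at least $1$. Using \eqref{eq:level} and then \eqref{eq:epsilon}, we find that
\[
 \frac{u_j(y)}{1+u_j(y)}
 \ge(1-\varepsilon)^N\xi\prod_{k\in F}(1+\sigma_{jk}a_i)
 \ge(1-\varepsilon)^N\xi\,(1+\varepsilon a_i)^{(L-N\varepsilon)/\varepsilon}
 \ge\eta e^{La_i}.
\]
If $i<N-1$, this is \eqref{eq:level} with $i+1$ in place of $i$. We may therefore continue up to $i=N-1$. At that stage the last display applies to the pair $(j_0,(\xi,\dots,\xi))$ of level $0$. Its left side is less than $1$ and its right side is at least $1$, a contradiction.
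\end{proof}

\subsection{Sharpness of the constants}

Let $G_m$ be the Gram matrix of $Z_m$. By Lemma \ref{lem:cover}(ii) and (iii), Lemma \ref{lem:converse} applies to $Z_m$ for each $K<\Lambda(L)$ once $m$ is large. Together with \eqref{eq:upper}, this gives
\begin{equation}
\label{eq:limit}
 \lim_{m\to\infty}\norm{G_m}=\Lambda(L).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:interpolation}]
We have $\delta(Z_m)=d_m\ge\delta$. Since all the $\delta_j$ equal $d_m$, Lemma \ref{lem:duality} and \eqref{eq:limit} give
\[
 M(Z_m)=\frac{\norm{G_m}}{d_m}\longrightarrow\frac{\Lambda(L)}\delta.
\]
In view of \eqref{eq:upper}, we conclude that $\Mcal(\delta)=\Lambda(L)/\delta$. The closed form and the two expansions are computed in Appendix \ref{app:identities}.
\end{proof}

\begin{proof}[Sharpness in Theorem \ref{thm:embedding}]
Let $\mu_m=\sum_{z\in Z_m}(1-|z|^2)[z]$. By \eqref{eq:dictionary} and Lemma \ref{lem:cover}(iv),
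\[
 A(\mu_m)=\norm{G_m},\qquad C^*(\mu_m)\le1+L.
\]
The inequality $e^s\ge es$ shows that $\Lambda(L)\ge eL$. Hence
\[
 \liminf_{m\to\infty}\frac{A(\mu_m)}{C^*(\mu_m)}\ge\frac{eL}{1+L}.
\]
The right side tends to $e$ as $\delta\to0$.
\end{proof}

\begin{proof}[Sharpness in Theorem \ref{thm:riesz}]
Lemma \ref{lem:cover} gives $c_H(Z_m)\le(1+L)/d_m$, so
\[
 \liminf_{m\to\infty}\frac{M(Z_m)}{c_H(Z_m)}\ge\frac{eL}{1+L}.
\]
Letting $\delta\to0$ proves that $e$ is optimal in (i). By Lemma \ref{lem:duality}, the best upper and lower constants in (ii) for the sequence $Z_m$ are $\norm{G_m}$ and $d_m^2/\norm{G_m}$. By \eqref{eq:limit}, they tend to $\delta\Mcal(\delta)$ and $\delta/\Mcal(\delta)$.
\end{proof}

\section{Scope of the supersolution method}
\label{sec:scope}

\subsection{The weighted Hilbert inequality}

Let $\lambda_1,\dots,\lambda_n$ be distinct real numbers, $n\ge2$, and let $r_j=\min_{k\ne j}|\lambda_j-\lambda_k|$. Montgomery and Vaughan \cite{MV1974} proved that
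\begin{equation}
\label{eq:MV}
 \left|\sum_{j\ne k}\frac{c_j\overline{c_k}}{\lambda_j-\lambda_k}\right|
 \le K\sum_j\frac{|c_j|^2}{r_j}
\end{equation}
with $K=3\pi/2$. Preissmann \cite{Preissmann1984} lowered the constant to $1.315\ldots\pi$. One of his lemmas, reproved in \cite{Yangjit2023}, states that
\begin{equation}
\label{eq:spacing}
 \sum_{k\ne j}\frac{r_jr_k}{(\lambda_j-\lambda_k)^2}\le\frac{\pi^2}3
 \qquad\text{for every }j.
\end{equation}
Combining it with \eqref{eq:gram} gives a smaller constant.

\begin{proposition}
Inequality \eqref{eq:MV} holds with $K=2\pi/\sqrt3=1.154\ldots\pi$.
\end{proposition}

\begin{proof}
Put $H_{jk}=\sqrt{r_jr_k}/(\lambda_j-\lambda_k)$ for $j\ne k$, and $H_{jj}=0$. We must show that $\norm H\le2\pi/\sqrt3$. Map the points $\lambda_j+i\varepsilon r_j$ of the upper half-plane into $\D$ by the Cayley transform. Up to conjugation by a diagonal unitary matrix, their Gram matrix is
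\[
 G=\left(\frac{2i\varepsilon\sqrt{r_jr_k}}{\lambda_j-\lambda_k+i\varepsilon(r_j+r_k)}\right)_{j,k}
 =I+2i\varepsilon H+O(\varepsilon^2).
\]
Since $H$ is real and skew-symmetric, $iH$ is Hermitian with symmetric spectrum. Thus $\norm G=1+2\varepsilon\norm H+O(\varepsilon^2)$. On the other hand, $\sigma_{jk}\le4\varepsilon^2H_{jk}^2$ for $j\ne k$. By \eqref{eq:spacing}, \eqref{eq:gram}, and \eqref{eq:asymptotics},
\[
 \norm G\le\Lambda\left(\frac{4\pi^2\varepsilon^2}3\right)
 =1+\frac{4\pi\varepsilon}{\sqrt3}+O(\varepsilon^2).
\]
Now let $\varepsilon\downarrow0$.
\end{proof}

This is a by-product, and it does not determine the best constant in \eqref{eq:MV}. Selberg is reported to have obtained $K=3.2$ by an unpublished argument; see \cite{Yangjit2023}.

\subsection{Other kernels}

The proof depends on the factorization \eqref{eq:cauchy} of the principal minors, which is a special feature of the Szeg\H{o} kernel in one variable. It does not give the sharp embedding constants for weighted Bergman spaces or for the Hardy space of the ball considered in \cite{PTW2007}.

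\appendix

\section{Cauchy's identity and the function \texorpdfstring{$\Lambda$}{Lambda}}
\label{app:identities}

\subsection{Cauchy's identity}
With $b_j$ as in Lemma \ref{lem:duality},
\[
 1-b_j(z)\overline{b_j(w)}
 =\frac{(1-|z_j|^2)(1-z\overline w)}{(1-\overline{z_j}z)(1-z_j\overline w)}.
\]
Taking $z=z_k$ and $w=z_l$ gives
\[
 G_{kl}-G_{kj}G_{jl}=b_j(z_k)\,G_{kl}\,\overline{b_j(z_l)}.
\]
The left side is the Schur complement of the entry $G_{jj}=1$, and $|b_j(z_k)|^2=1-\sigma_{jk}$. Induction on the size of a finite index set $S$ therefore yields
\begin{equation}
\label{eq:cauchy}
 \det(G_{jk})_{j,k\in S}=\prod_{\substack{j,k\in S\\ j<k}}(1-\sigma_{jk}).
\end{equation}

\subsection{The function \texorpdfstring{$\Lambda$}{Lambda}}
The function $\log(1+1/h)+Lh$ is convex for $h>0$, and its derivative vanishes when $h(1+h)=1/L$. Write
\[
 L=2(\cosh t-1)=e^{-t}(e^t-1)^2,\qquad t>0.
\]
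The minimum is then attained at $h=1/(e^t-1)$. There $1+1/h=e^t$ and $Lh=1-e^{-t}$, so
\[
 \Lambda(L)=\exp(t+1-e^{-t}).
\]
If $L=2\log(1/\delta)$, then $1/\delta=\exp(\cosh t-1)$, and hence
\[
 \frac{\Lambda(L)}\delta=\exp(t+\sinh t).
\]
As $L\to\infty$ we have $e^t=L+2+O(1/L)$, and as $L\to0$ we have $t=\sqrt L+O(L^{3/2})$. Consequently,
\begin{equation}
\label{eq:asymptotics}
 \Lambda(L)=e(L+1)+O(1/L)\quad(L\to\infty),
 \qquad
 \Lambda(L)=1+2\sqrt L+O(L)\quad(L\to0).
\end{equation}
These are the expansions in Theorem \ref{thm:interpolation}.

\end{document}
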